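\documentclass[fleqn,11pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medskip}

\title{On Leray solutions to the forced Navier-Stokes equations without vertical viscosity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}\\
Global weak solutions with the energy inequality are constructed for the three-dimensional incompressible Navier-Stokes equations with horizontal viscosity only. The initial velocity is arbitrary in $L^2$. The force is either generic in the natural energy class, or contains a non-degenerate white noise of arbitrarily small amplitude. The unforced case is not settled. The vertical compactness that viscosity no longer provides is obtained from transport in two non-parallel directions of the plane of time and height, together with the Kolmogorov-Riesz theorem.
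\footnotetext[1]{2020 Mathematics Subject Classification; 35Q30, 35D30, 35R60, 76D03.}
\footnotetext[2]{Key words; anisotropic Navier-Stokes equations, Leray solution, martingale solution, vanishing vertical viscosity, compactness.}

\section{Introduction.}

The eddy viscosities used for the ocean and the atmosphere are much smaller in the vertical direction than in the horizontal ones (see \cite{CDGG2}). Setting the vertical viscosity to zero keeps the energy law of the Navier-Stokes equations, but removes the smoothing in one direction. It leads to the anisotropic system
\begin{align}\label{ANS}
&\partial_tu+\dv(u\otimes u)-\Delta_hu+\nabla p=f+\partial_tZ,\quad \dv u=0,\quad u(0)=u_0,
\end{align}
on $(0,T)\times\Omega$. Here $T>0$ is arbitrary, and $\Omega$ is $\R^3$ or $\T^3=(\R/\mathbb{Z})^3$. We write $x=(x_h,x_3)$, $\nabla_h=(\partial_1,\partial_2)$, $\Delta_h=\partial_1^2+\partial_2^2$, and
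\begin{align*}
&u=(v,w),\quad v=(u_1,u_2),\quad w=u_3.
\end{align*}
Let $H$ be the space of divergence free fields in $L^2(\Omega)$. For $s\in\R$, let $H_h^s$ be the Hilbert space of divergence free fields with norm $\|(1-\Delta_h)^{s/2}u\|_2$. The force has two parts,
\begin{align*}
&f\in L^2(0,T;H_h^{-1}),\qquad Z\in\Zc:=\{Z\in C([0,T];H\cap H^3(\Omega));\ Z(0)=0\}.
\end{align*}
The class of $f$ is the natural one for the energy inequality. The part $\partial_tZ$ allows for a white noise,
\begin{align}\label{noise}
&Z(t,x)=\sum_kW_k(t)\sigma_k(x),\qquad \sigma_k\in H\cap H^3(\Omega),\quad \sum_k\|\sigma_k\|_{H^3}^2<\infty,
\end{align}
with independent real Brownian motions $W_k$. The noise is called non-degenerate if the third components $\sigma_{k,3}$ satisfy
\begin{align}\label{nondeg}
&\sum_k|\nabla_h\sigma_{k,3}(x)|^2>0,\quad\text{a.a. }x\in\Omega.
\end{align}

\begin{example}
\mbox{}\\
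One Brownian motion is enough. For any $\eta\neq0$, \eqref{nondeg} holds with $\sigma_1=\eta\,(0,0,\sin2\pi x_1)$ on $\T^3$, and with $\sigma_1=\eta\operatorname{curl}(0,e^{-|x|^2},0)$ on $\R^3$.
\end{example}

\begin{example}
\mbox{}\\
If the $\sigma_k$ are real analytic, for instance Fourier modes on $\T^3$, then \eqref{nondeg} holds as soon as one of the $\sigma_{k,3}$ depends on $x_h$.
\end{example}

Use the notation $(a\otimes b):\nabla Z=\sum_{i,j}a_ib_j\partial_iZ_j$ and $\dv(a\otimes b)=\sum_i\partial_i(a_ib)$. A \emph{Leray solution} of \eqref{ANS} is a field $u\in L^2(0,T;H_h^1)$, weakly continuous from $[0,T]$ to $H$, with $u(0)=u_0$, which solves \eqref{ANS} against smooth, compactly supported, divergence free test fields, and for which $U=u-Z$ satisfies
\begin{align}\label{energy}
&\frac12\|U(t)\|_2^2+\int_0^t(\nabla_hu,\nabla_hU)ds\leq\frac12\|u_0\|_2^2+\int_0^t\langle f,U\rangle ds-\int_0^t\!\!\int_\Omega u\otimes u:\nabla Z\,dxds
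\end{align}
for all $t\in[0,T]$. When $Z=0$, this is the usual energy inequality. A \emph{martingale solution} consists of a filtered probability space, a Wiener process $Z$ for that filtration with the law of \eqref{noise}, and an adapted process $u$ which is almost surely a Leray solution. A \emph{vanishing viscosity sequence} is a sequence of Leray solutions of the systems obtained by adding a vertical viscosity $\eps_n>0$ to \eqref{ANS}, with $\eps_n\to0$ (see Section \ref{S2}). The following theorem is the main result.

\begin{theorem}\label{main}
\mbox{}\\
(i) Let $0<s\leq1$ and $Z=0$. There is a dense $G_\delta$ set of forces $f$ in $L^2(0,T;H_h^{-s})$, for each of which \eqref{ANS} has a Leray solution for every $u_0\in H$.\\
(ii) Let $f\in L^2(0,T;H_h^{-1})$ be arbitrary, possibly zero, and let $Z$ satisfy \eqref{noise}-\eqref{nondeg}. For almost every path of $Z$, \eqref{ANS} has a Leray solution for every $u_0\in H$. For every $u_0\in H$ there is also a martingale solution.\\
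For the forces in (i) and the paths in (ii), every vanishing viscosity sequence has a subsequence converging in $L^r_{loc}$, $1\leq r<2$, to a Leray solution of \eqref{ANS}.
\end{theorem}

The existence problem with $f=Z=0$ is not solved here. For that case, as for any other force, the method locates the possible loss of compactness.

\begin{theorem}\label{anyforce}
\mbox{}\\
Let $f\in L^2(0,T;H_h^{-1})$, $Z\in\Zc$ and $u_0\in H$. Let $u=(v,w)$ be the weak limit of a vanishing viscosity sequence. Then the sequence converges strongly in $L^1$ on every bounded measurable subset of $\{\nabla_hw\neq0\}$. If $\nabla_hw\neq0$ a.e., then $u$ is a Leray solution of \eqref{ANS}.
\end{theorem}

With viscosity in all directions, global solutions for $L^2$ data go back to Leray \cite{L} and Hopf \cite{Ho}, and with noise to \cite{BT}, \cite{FG}. Their compactness argument does not apply to \eqref{ANS}, since the energy does not control oscillations of $v$ in $x_3$ (see \cite[Chapter 6]{BCD}). The theory of \eqref{ANS} has instead been built on vertical regularity of the data. For more than half a vertical derivative in $L^2$, local existence, and global existence for small data, are proven in \cite{CDGG1}, and uniqueness in \cite{I}. Critical spaces are treated in \cite{P}, and classes of large data with a small parameter in \cite{CZ}, \cite{LPZ}. With noise, \cite{LZZ} treats two dimensions, and \cite{BM} three dimensions with an added nonlinear damping, both for data with one vertical derivative. I know of no earlier construction of Leray solutions to \eqref{ANS} for general $L^2$ data, with or without noise.

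The compactness used here comes from the work of Arkeryd and Nouri \cite{AN1}, \cite{AN2} on stationary discrete velocity Boltzmann equations in the plane. There each density is controlled along its own velocity only. Once it is integrated along a second, non-parallel velocity, it becomes compact by the Kolmogorov-Riesz theorem, and products of two densities pass to the limit. We read the equation for $v$ as such a system in the plane $(t,x_3)$. The horizontal position $x_h$ labels the densities, and the density with label $x_h$ moves with the velocity $(1,w(t,x_h,x_3))$. The assumption in \cite{AN1} that no two velocities are parallel becomes
\begin{align}\label{transversal}
&w(t,x_h+y,x_3)\neq w(t,x_h,x_3).
\end{align}
Where \eqref{transversal} holds, the oscillations of $v$ at the two points are uncorrelated. For small $y$, horizontal viscosity makes them almost equal. Hence they vanish.

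Some other ingredients also have predecessors. Lemma \ref{two} is a form of the div-curl lemma of Murat and Tartar \cite{M}, \cite{T}, and its proof uses a kernel with a jump, as in Bony's functional \cite{Bo}. Turning regularity in the label into regularity in the transport variable is the principle of kinetic hypoellipticity \cite{Bou}. Renormalization is due to \cite{DL}, and is applied to a fluid velocity in \cite{LV}. Lemma \ref{limit} is a concentration-cancellation statement in the sense of \cite{DM}. Irregular paths are used as a source of non-degeneracy in \cite{CG}.

The proof starts from approximations with vertical viscosity, for which the pressure is estimated without any vertical derivative of $v$. This gives a renormalized equation for $v$, and almost one time derivative for the part of $w$ not directly produced by the force. Strong convergence under \eqref{transversal} is proven in Section \ref{S3}. Section \ref{S4} passes to the limit, and shows that \eqref{transversal} holds when the force is too rough in time to be balanced by the nonlinear terms. Section \ref{S5} checks this roughness for generic and for random forces.

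\section{Approximations.}\label{S2}

Fix $u_0$ and $f$. Let $Z^n\to Z$ in $\Zc$, let $\eps_n\in(0,1]$ tend to zero, and set $L_n=\Delta_h+\eps_n\partial_3^2$. Let $J_n$ be either the identity, or the convolution with a smooth probability density supported in the ball of radius $1/n$. Consider
\begin{align}\label{app}
&\partial_tU^n+\tilde u^n\cdot\nabla u^n-L_nu^n+\nabla p^n=f,\quad\dv u^n=0,\quad u^n(0)=u_0,
\end{align}
where $U^n=u^n-Z^n$ and $\tilde u^n=(\tilde v^n,\tilde w^n)=J_nu^n$. By an approximation we mean a weak solution $u^n\in L^2(0,T;H^1(\Omega))$ of \eqref{app}, weakly continuous in $H$, such that for all $t$,
\begin{align}\label{energy-n}
&\frac12\|U^n(t)\|_2^2+\int_0^t\Big((\nabla_hu^n,\nabla_hU^n)+\eps_n(\partial_3u^n,\partial_3U^n)\Big)ds\nonumber\\
&\qquad\leq\frac12\|u_0\|_2^2+\int_0^t\langle f,U^n\rangle ds-\int_0^t\!\!\int_\Omega\tilde u^n\otimes u^n:\nabla Z^n\,dxds.
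\end{align}
Since $\eps_n>0$, approximations exist by the classical theory (\cite{L}, \cite{Ho}, \cite{BT}). When $J_n$ is a convolution, the equation is Leray's regularized one. Its solution is then unique, depends continuously on $Z^n$, and up to time $t$ depends only on $Z^n|_{[0,t]}$. A vanishing viscosity sequence is the case where $J_n$ is the identity and $Z^n=Z$.

For local statements, functions on $\T^3$ are viewed as periodic functions on $\R^3$. A cylinder is a set $Q=(0,T)\times B$, with $B$ a ball of $\R^3$. Constants $c$ may depend on the data, on cylinders and on test functions, but not on $n$. For $y\in\R^2$ and $\tau>0$, set
\begin{align*}
&\delta_yg(t,x)=g(t,x_h+y,x_3)-g(t,x),\qquad\delta^\tau g(t,x)=g(t+\tau,x)-g(t,x).
\end{align*}

\begin{lemma}\label{bounds}
The approximations satisfy
\begin{align}\label{apriori}
&\sup_t\|u^n(t)\|_2^2+\int_0^T\Big(\|\nabla_hu^n\|_2^2+\eps_n\|\partial_3u^n\|_2^2\Big)dt\leq c.
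\end{align}
A subsequence converges to some $u=(v,w)$ weakly in $L^2(0,T;H_h^1)$, and weakly in $H$ uniformly in $t$. Moreover, $w^n$ and $\tilde w^n$ converge strongly to $w$ in $L^2(Q)$ for every cylinder $Q$.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{bounds}.}\\
The gradients $\nabla Z^n$ are uniformly bounded in $L^2\cap L^\infty$, so \eqref{apriori} follows from \eqref{energy-n} and Gronwall's lemma. Since $L^1\subset H^{-2}$, the sequence $\partial_tU^n$ is bounded in $L^2(0,T;H^{-3})$. The weak convergences follow, using Ascoli's theorem. By incompressibility, $\partial_3w^n=-\dv_hv^n$, so $w^n$ is bounded in $L^2(0,T;H^1(\Omega))$. The Aubin-Lions lemma for $w^n-Z^n_3$ gives the strong convergence of $w^n$, and with it that of $\tilde w^n$.\cqfd

From now on this subsequence is fixed. Set $D_n(t)=2+\|\nabla_hu^n(t)\|_2$. By \eqref{apriori}, $(D_n)$ is bounded in $L^2(0,T)$.

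\begin{lemma}\label{pressure}
The pressure splits as $p^n=\pi^n+q^n$, where $(\pi^n)$ is bounded in $L^2((0,T)\times\Omega)$, and $(\nabla q^n)$ is bounded and equi-integrable in $L^1(Q)$ for every cylinder $Q$.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{pressure}.}\\
Drop the index $n$. Since $\partial_3(\tilde ww)=-w\dv_h\tilde v-\tilde w\dv_hv$,
\begin{align}\label{G}
&-\Delta p=\sum_{i,j}\partial_i\partial_j(\tilde u_iu_j)=\dv G,\qquad G=(G_h,G_3)=\big(\dv_h(\tilde v\otimes v),\ \tilde v\cdot\nabla_hw+v\cdot\nabla_h\tilde w\big).
\end{align}
Hence $p=\int_0^\infty e^{s\Delta}\dv G\,ds$. The field $G$ contains horizontal derivatives only. H\"older's inequality, and the embedding $H^1\subset L^6$ in each horizontal plane, give for a.a. $t$
\begin{align}\label{Gbounds}
&\|G\|_1\leq cD,\qquad\int\|G(\cdot,x_3)\|_{L^{3/2}(dx_h)}\,dx_3\leq cD^2.
\end{align}
For $s\leq1$, one derivative of the heat kernel costs $s^{-1/2}$. Passing from $L^1$ to $L^2$ vertically costs $s^{-1/4}$, and passing from $L^{3/2}$ to $L^2$ horizontally costs $s^{-1/6}$. Thus
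\begin{align}
&\|e^{s\Delta}\dv G\|_2\leq cs^{-11/12}D^2,\qquad\|\nabla e^{s\Delta}\dv G\|_1\leq cs^{-1}D,\qquad0<s\leq1,\nonumber\\
&\|\nabla e^{s\Delta}\dv G\|_\infty\leq cs^{-5/2}D,\qquad s>0.\label{heat}
\end{align}
Let $\pi(t)$ be the part of the integral for $p(t)$ where $s<D(t)^{-12}$, and $q(t)$ the rest. Then, for every ball $B$,
\begin{align*}
&\|\pi\|_2\leq cD,\qquad\|\nabla q\|_{L^1(B)}\leq cD\ln D,\qquad\|\nabla q\|_\infty\leq cD^{19}.
\end{align*}
The first bound is the claim on $\pi$. For a measurable $E\subset Q$ and $\Lambda\geq3$, the other two give
\begin{align*}
&\int_E|\nabla q|\,dxdt\leq c\Lambda^{19}|E|+c\int_{\{D>\Lambda\}}D\ln D\,dt\leq c\Lambda^{19}|E|+c\,\frac{\ln\Lambda}{\Lambda},
\end{align*}
which is the claim on $q$.\cqfd

Write $f=g_0+\partial_1g_1+\partial_2g_2$ with $g_j\in L^2(0,T;H)$. Denote by $V^n=v^n-Z_h^n$ the horizontal part of $U^n$, and set $V=v-Z_h$. By \eqref{app},
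\begin{align}\label{eqV}
&\partial_tV^n+\tilde u^n\cdot\nabla V^n=A^n+\partial_1P_1^n+\partial_2P_2^n+\eps_n\partial_3^2V^n,
\end{align}
where
\begin{align*}
&A^n=g_{0,h}+L_nZ_h^n-\tilde u^n\cdot\nabla Z_h^n-\nabla_hq^n,\qquad P_j^n=\partial_jV^n+g_{j,h}-\pi^ne_j,\quad j=1,2.
\end{align*}
By Lemmas \ref{bounds} and \ref{pressure}, $(A^n)$ is bounded and equi-integrable in $L^1(Q)$ for every $Q$, and $(P_j^n)$ is bounded in $L^2$.

\begin{lemma}\label{renormalized}
Let $\beta\in C^2(\R^2)$ have bounded first and second derivatives. Then, in the sense of distributions,
\begin{align}\label{ren}
\partial_t\beta(V^n)+\dv\big(\tilde u^n\beta(V^n)\big)&=\beta'(V^n)A^n+\sum_{j=1}^2\partial_j\big(\beta'(V^n)P_j^n\big)+\eps_n\partial_3\big(\beta'(V^n)\partial_3V^n\big)\nonumber\\
&\quad-\sum_{j=1}^2\beta''(V^n)(\partial_jV^n,P_j^n)-\eps_n\beta''(V^n)(\partial_3V^n,\partial_3V^n).
\end{align}
\end{lemma}

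\noindent\underline{Proof of Lemma \ref{renormalized}.}\\
For fixed $n$, $V^n\in L^2(0,T;H^1)$, so that $\tilde u^n\cdot\nabla V^n\in L^1$. Thus $\partial_tV^n$ is the sum of a locally integrable function and the divergence of an $L^2$ function. Mollify \eqref{eqV} in $x$ and apply the chain rule. Along a subsequence, the mollified functions converge to $V^n$ a.e. and in $L^2(0,T;H^1)$. Each term then converges by dominated convergence. Finally, $\beta'(V^n)(\tilde u^n\cdot\nabla V^n)=\dv(\tilde u^n\beta(V^n))$.\cqfd

The direct effect of the force on the vertical velocity is
\begin{align}\label{zeta}
&\zeta(t)=Z_3(t)+\int_0^te^{(t-s)\Delta_h}f_3(s)ds.
\end{align}
It belongs to $L^2((0,T)\times\Omega)$, depends continuously on $f$, and does not depend on $u_0$. The next lemma shows that the rest of $w$ has almost one derivative in time.

\begin{lemma}\label{time}
For every ball $B$ and $0<\tau<\min(T,\frac12)$,
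\begin{align*}
&\int_0^{T-\tau}\!\!\int_B|\delta^\tau(w-\zeta)|\,dxdt\leq c\,\tau|\ln\tau|^2.
\end{align*}
\end{lemma}

\noindent\underline{Proof of Lemma \ref{time}.}\\
Work first with a fixed $n$, and drop the index. Denote by $\|\cdot\|_*$ the norm of $L^1(\Omega)+L^\infty(\Omega)$. It is dominated by the $L^1$, $L^2$ and $L^\infty$ norms, and dominates the $L^1(B)$ norm, up to constants. Let $S(t)=e^{tL}$. The kernel of $LS(\sigma)$ has $L^1$ norm at most $c/\sigma$, uniformly in $\eps$, by scaling. Hence, as operators for $\|\cdot\|_*$,
\begin{align}\label{analytic}
&\|(S(\tau)-1)S(\sigma)\|\leq c\min(1,\tau/\sigma).
\end{align}
The function $\omega(t)=w(t)-Z_3(t)-\int_0^tS(t-s)f_3(s)ds$ satisfies
\begin{align*}
&\omega(t)=S(t)u_{0,3}+\int_0^tS(t-s)N(s)ds,\qquad N=LZ_3-\tilde u\cdot\nabla w-\partial_3p.
\end{align*}
We claim that
\begin{align}\label{log}
&\|S(\sigma)N(t)\|_*\leq cD(t)\ln\Big(2+\frac1\sigma\Big),\qquad\sigma>0.
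\end{align}
The term $LZ_3$ is bounded in $L^2$. The term $\tilde u\cdot\nabla w=\tilde v\cdot\nabla_hw-\tilde w\dv_hv$ is bounded by $cD$ in $L^1$. For the pressure, \eqref{G} and $\partial_3^2=\Delta-\Delta_h$ give
\begin{align*}
&\partial_3p=\int_0^1e^{s\Delta}\big(\partial_3\dv_hG_h-\Delta_hG_3\big)ds+(e^\Delta-1)G_3+\int_1^\infty\partial_3e^{s\Delta}\dv G\,ds.
\end{align*}
By \eqref{Gbounds} and \eqref{heat}, the last two terms are bounded by $cD$ in $\|\cdot\|_*$. In the first term, at least one of the two derivatives is horizontal. After $S(\sigma)$ is applied, its $L^1$ norm is therefore at most
\begin{align*}
&c\|G\|_1\int_0^1(s+\sigma)^{-1/2}s^{-1/2}ds\leq cD\ln\Big(2+\frac1\sigma\Big).
\end{align*}
This proves \eqref{log}. Write $S(t-s)=S(\frac{t-s}2)^2$. By \eqref{analytic} and \eqref{log},
\begin{align*}
\|\delta^\tau\omega(t)\|_*&\leq c\min\Big(1,\frac\tau t\Big)+c\int_0^t\min\Big(1,\frac\tau{t-s}\Big)\ln\Big(2+\frac2{t-s}\Big)D(s)ds\\
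&\quad+c\int_t^{t+\tau}\ln\Big(2+\frac1{t+\tau-s}\Big)D(s)ds.
\end{align*}
The integral of the right hand side over $t\in(0,T-\tau)$ is at most $c\tau|\ln\tau|^2$. When $n\to\infty$, $\omega$ converges weakly in $L^2$ to $w-\zeta$, and the lemma follows by lower semicontinuity.\cqfd

\section{Compactness from two transport directions.}\label{S3}

The first lemma concerns two densities transported in the plane $(t,z)$. Its proof rests on the strong compactness of integrated densities, as in \cite{AN1}.

\begin{lemma}\label{two}
On $(0,T)\times\R$, let
\begin{align*}
&\partial_ta_n+\partial_zb_n=\mu_n,\qquad\partial_ta_n'+\partial_zb_n'=\mu_n'.
\end{align*}
Assume that $(a_n,a_n')\to(a,a')$ weakly-$*$ in $L^\infty$, that $(b_n,b_n')\to(b,b')$ weakly in $L^2_{loc}$, and that $(\mu_n)$ and $(\mu_n')$ are bounded in $L^1_{loc}$. Then $a_nb_n'-b_na_n'\to ab'-ba'$ in the sense of distributions.
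\end{lemma}

\noindent\underline{Proof of Lemma \ref{two}.}\\
For $0<r<1$, let $K_r(z)=(1-z/r)1_{(0,r)}(z)$ and $\rho_r=r^{-1}1_{(0,r)}$. The derivative of $K_r$ is the Dirac mass at the origin minus $\rho_r$. With convolutions taken in $z$, the function $\Phi_n=K_r*a_n'$ satisfies
\begin{align*}
&|\Phi_n|\leq cr,\qquad\partial_z\Phi_n=a_n'-\rho_r*a_n',\qquad\partial_t\Phi_n=K_r*\mu_n'-b_n'+\rho_r*b_n'.
\end{align*}
Let $\chi\in C_c^\infty((0,T)\times\R)$. The function $\chi\Phi_n$ is bounded, with bounded $z$-derivative and integrable $t$-derivative. By mollification, it can be used as a test function in the equation for $a_n$. This gives
\begin{align*}
\iint\chi(a_nb_n'-b_na_n')&=\iint\chi\big(a_n\,\rho_r*b_n'-b_n\,\rho_r*a_n'\big)\\
&\quad+\iint\chi a_n\,K_r*\mu_n'+\iint\Phi_n(a_n\partial_t\chi+b_n\partial_z\chi+\mu_n\chi).
\end{align*}
The second line is bounded by $cr$, since $\|K_r\|_1\leq r$.

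For fixed $r$, the integrated density $\rho_r*a_n'$ is uniformly bounded, and so is its $z$-derivative. Its $t$-derivative is bounded in $L^1_{loc}$, by the equation for $a_n'$. By the Kolmogorov-Riesz theorem, it converges to $\rho_r*a'$ strongly in $L^1_{loc}$, hence in $L^2_{loc}$. The same argument applies to $\rho_r(-\,\cdot)*(\chi a_n)$. Move the convolution in $\chi a_n\,\rho_r*b_n'$ onto $\chi a_n$. Then every product in the first line of the right hand side passes to the limit, so that
\begin{align*}
&\limsup_{n\to\infty}\Big|\iint\chi(a_nb_n'-b_na_n')-\iint\chi\big(a\,\rho_r*b'-b\,\rho_r*a'\big)\Big|\leq cr.
\end{align*}
Let $r\to0$.\cqfd

\begin{lemma}\label{strong}
Let $E$ be a measurable subset of a cylinder, such that
\begin{align}\label{notflat}
&\liminf_{y\to0}\big|E\cap\{\delta_yw=0\}\big|=0.
\end{align}
Then $u^n$ converges strongly to $u$ in $L^1(E)$.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{strong}.}\\
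Let $\beta\in C_c^2(\R^2)$ and $\theta^n=\beta(V^n)$. Consider any subsequence along which $\theta^n$ has a weak-$*$ limit $\theta$ in $L^\infty$. Since $(\nabla_h\theta^n)$ is bounded in $L^2$, on every cylinder $Q$
\begin{align*}
&\|\delta_y\theta^n\|_{L^2(Q)}+\|\delta_y\theta\|_{L^2(Q)}\leq c|y|.
\end{align*}
A diagonal process over rational $y$ thus gives a further subsequence such that, for every $y\in\R^2$,
\begin{align*}
&(\theta^n-\theta)(t,x)\,(\theta^n-\theta)(t,x_h+y,x_3)\to C_y(t,x)\quad\text{weakly-$*$ in }L^\infty.
\end{align*}
The correlations $C_y$ satisfy
\begin{align}\label{Lip}
&\|C_y-C_{y'}\|_{L^1(Q)}\leq c|y-y'|,\qquad|C_y|\leq4\|\beta\|_\infty^2.
\end{align}
The main step is to show that
\begin{align}\label{uncorrelated}
&C_y\,\delta_yw=0\quad\text{a.e., for every }y\in\R^2.
\end{align}
For $\phi\in C_c^\infty(\R^2)$, define functions of $(t,x_3)$ by
\begin{align*}
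&a_n^\phi=\int\phi\,\theta^ndx_h,\qquad b_n^\phi=\int\phi\,\big(\tilde w^n\theta^n-\eps_n\beta'(V^n)\partial_3V^n\big)dx_h.
\end{align*}
Multiply \eqref{ren} by $\phi$, integrate in $x_h$, and move the outer horizontal derivatives onto $\phi$. By \eqref{apriori} and the bounds on $A^n$ and $P_j^n$, the sequence $\partial_ta_n^\phi+\partial_3b_n^\phi$ is bounded in $L^1_{loc}$. By Lemma \ref{bounds}, and since $\|\eps_n\partial_3V^n\|_{L^2}\leq c\sqrt{\eps_n}$,
\begin{align*}
&b_n^\phi-\int\phi\,w\,\theta^ndx_h\to0\quad\text{strongly in }L^2_{loc}.
\end{align*}
Take a second function $\psi\in C_c^\infty(\R^2)$. Up to a term tending to zero in $L^2_{loc}$, $a_n^\phi b_n^\psi-b_n^\phi a_n^\psi$ equals
\begin{align*}
&\iint\phi(x_h)\psi(x_h+y)\,\delta_yw(t,x)\,\theta^n(t,x)\,\theta^n(t,x_h+y,x_3)\,dx_hdy.
\end{align*}
By Lemma \ref{two}, its limit is the same integral with $\theta$ in place of $\theta^n$. On the other hand, the product of the two factors $\theta^n$ tends weakly-$*$ to the product of the two factors $\theta$, plus $C_y$. Hence
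\begin{align*}
&\iint\phi(x_h)\psi(x_h+y)\,\delta_yw\,C_y\,dx_hdy=0\quad\text{for a.a. }(t,x_3).
\end{align*}
As $\phi$ and $\psi$ are arbitrary, \eqref{uncorrelated} holds for almost every $y$. By \eqref{Lip}, $y\mapsto C_y\,\delta_yw$ is continuous with values in $L^1(Q)$, so it holds for every $y$.

Split $E$ according to whether $\delta_yw$ vanishes. By \eqref{Lip} and \eqref{uncorrelated},
\begin{align*}
&\lim_{n\to\infty}\int_E|\theta^n-\theta|^2=\int_EC_0\leq c|y|+4\|\beta\|_\infty^2\big|E\cap\{\delta_yw=0\}\big|.
\end{align*}
By \eqref{notflat}, the left hand side is zero. So $(\beta(V^n))$ is relatively compact in $L^2(E)$ for every $\beta\in C_c^2(\R^2)$.

Fix $\chi_0\in C_c^\infty(\R^2)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on the unit disc, and set
\begin{align}\label{trunc}
&\Theta_K(\xi)=\xi\,\chi_0(\xi/K),\qquad\xi\in\R^2,\quad K\geq1.
\end{align}
For each $K$, $(\Theta_K(V^n))$ is relatively compact in $L^1(E)$. By \eqref{apriori}, $\|V^n-\Theta_K(V^n)\|_{L^1(E)}\leq c/K$. Hence $(V^n)$ is relatively compact in $L^1(E)$, and converges there to its weak limit. The convergence of $w^n$ is given by Lemma \ref{bounds}.\cqfd

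\section{The passage to the limit.}\label{S4}

Strong convergence in $L^1$ still allows $|v^n|^2$ to concentrate, for instance in thin horizontal layers. The next lemma shows that such concentrations leave no trace in the equation.

\begin{lemma}\label{limit}
If $u^n\to u$ in $L^1(Q)$ for every cylinder $Q$, then $u$ is a Leray solution of \eqref{ANS}.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{limit}.}\\
We first prove that
\begin{align}\label{nonlinear}
&\dv(\tilde u^n\otimes u^n)\to\dv(u\otimes u)\quad\text{in the sense of distributions.}
\end{align}
On every cylinder, $\tilde u^n\to u$ strongly in $L^1$ and weakly in $L^2$, while $w^n$ and $Z_h^n$ converge strongly in $L^2$. So only the term $\dv(\tilde u^n\otimes V^n)$ needs to be considered. With $\Theta_K$ from \eqref{trunc}, set $\gamma_K(\xi)=\xi-\Theta_K(\xi)$. It vanishes for $|\xi|\leq K$, and
\begin{align*}
&|\gamma_K(\xi)|\leq|\xi|,\qquad|\gamma_K'|\leq c,\qquad|\gamma_K''|\leq c/K.
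\end{align*}
Apply \eqref{ren} to the components of $\gamma_K$, with a test function $\varphi\in C_c^\infty(Q)$. The terms containing $\gamma_K''$ are bounded by $c/K$. Hence
\begin{align*}
&\Big|\iint\gamma_K(V^n)\,\tilde u^n\cdot\nabla\varphi\Big|\leq\frac cK+c\int_{Q\cap\{|V^n|>K\}}\Big(|V^n|+|A^n|+|P_1^n|+|P_2^n|+\eps_n|\partial_3V^n|\Big).
\end{align*}
The integrand on the right is equi-integrable, and the domain of integration has measure at most $c/K^2$. So the left hand side tends to zero when $K\to\infty$, uniformly in $n$. For fixed $K$, $\tilde u^n\otimes\Theta_K(V^n)\to u\otimes\Theta_K(V)$ in $L^1(Q)$, and this limit tends to $u\otimes V$ in $L^1(Q)$ when $K\to\infty$. This proves \eqref{nonlinear}.

The other terms of \eqref{app} are linear, so $u$ solves \eqref{ANS} against divergence free test fields. By Lemma \ref{bounds}, $u$ is weakly continuous and $u(0)=u_0$.

It remains to pass to the limit in \eqref{energy-n}. The tensors $\tilde u^n\otimes u^n$ are bounded in $L^\infty(0,T;L^1)$. The field $1_{(0,t)}Z$ is a limit of test fields in $L^1(0,T;H^3)$, hence in $L^1(0,T;W^{1,\infty})$. Together with $Z^n\to Z$ in $\Zc$, \eqref{nonlinear} then gives the convergence of the last term of \eqref{energy-n}. On the left hand side, write $u^n=U^n+Z^n$ and discard $\eps_n\|\partial_3U^n\|_2^2$. The remaining squares are weakly lower semicontinuous, the term $\eps_n(\partial_3Z^n,\partial_3U^n)$ tends to zero in $L^1(0,T)$, and the other terms converge. This gives \eqref{energy}.\cqfd

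\noindent\underline{Proof of Theorem \ref{anyforce}.}\\
For $j=1,2$, the quotient $r^{-1}\delta_{re_j}w$ tends to $\partial_jw$ in $L^2$ when $r\to0$. Hence, for every cylinder $Q$, the set $E=Q\cap\{\partial_jw\neq0\}$ satisfies \eqref{notflat}. The theorem follows from Lemmas \ref{strong} and \ref{limit}.\cqfd

Condition \eqref{notflat} involves the unknown limit. It is now derived from a condition on the force alone. With $\zeta$ from \eqref{zeta}, set
\begin{align*}
&m_B(y,\tau)=\Big|\Big\{(t,x)\in(0,T-\tau)\times B;\ |\delta^\tau\delta_y\zeta(t,x)|\leq\tau|\ln\tau|^3\Big\}\Big|.
\end{align*}
Call the pair $(f,Z)$ \emph{rough} if
\begin{align}\label{rough}
&\liminf_{y\to0}\ \liminf_{\tau\to0}\ m_B(y,\tau)=0\quad\text{for every ball }B.
\end{align}

\begin{lemma}\label{roughlemma}
If $(f,Z)$ is rough, then for any $u_0\in H$ the limit $u$ in Lemma \ref{bounds} is a Leray solution of \eqref{ANS}. Moreover, $u^n\to u$ in $L^r(Q)$ for $1\leq r<2$ and every cylinder $Q$.
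\end{lemma}

\noindent\underline{Proof of Lemma \ref{roughlemma}.}\\
Fix $Q=(0,T)\times B$ and $y\in\R^2$. Let $F=Q\cap\{\delta_yw=0\}$, and let $F_\tau$ be the set of $(t,x)\in F$ such that $(t+\tau,x)\in F$. By the continuity of translations in $L^1$, $|F_\tau|\to|F|$ when $\tau\to0$. On $F_\tau$,
\begin{align*}
&\delta^\tau\delta_y\zeta=-\delta^\tau\delta_y(w-\zeta).
\end{align*}
By Lemma \ref{time} on a larger ball, the right hand side exceeds $\tau|\ln\tau|^3$ in absolute value only on a set of measure at most $c/|\ln\tau|$. Therefore $|F_\tau|\leq m_B(y,\tau)+c/|\ln\tau|$, and
\begin{align*}
&\big|Q\cap\{\delta_yw=0\}\big|\leq\liminf_{\tau\to0}m_B(y,\tau).
\end{align*}
By \eqref{rough}, $E=Q$ satisfies \eqref{notflat}. Lemmas \ref{strong} and \ref{limit} apply. The convergence in $L^r$ follows by interpolation with \eqref{apriori}.\cqfd

\section{Generic and random forces.}\label{S5}

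Denote by $B_l$ the ball of radius $l$ centered at the origin.

\begin{lemma}\label{generic}
Let $0<s\leq1$. The pair $(f,0)$ is rough for all $f$ in a dense $G_\delta$ subset of $L^2(0,T;H_h^{-s})$.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{generic}.}\\
For integers $k,l\geq1$, set $y_k=(\frac1{2k},0)$. Let $\mathcal U_{kl}$ be the set of $f$ for which there is a $\tau<\min(T,\frac1{2l})$ with $m_{B_l}(y_k,\tau)<1/l$. If $f$ belongs to all the $\mathcal U_{kl}$, then $(f,0)$ is rough. By Baire's theorem, it is enough to prove that each $\mathcal U_{kl}$ is open and dense.

It is open, since $\zeta$ depends continuously on $f$, and the measure of a set $\{|g|\leq\text{const}\}$ is upper semicontinuous under convergence of $g$ in measure.

For the density, start from an $f$ in the dense subspace $L^2(0,T;H)$. Then $\partial_t\zeta\in L^2$, so that
\begin{align}\label{smoothpart}
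&\|\delta^\tau\delta_{y_k}\zeta\|_{L^2((0,T-\tau)\times B_l)}\leq c\tau.
\end{align}
Let $\lambda=2\pi kj$, with $j$ a large odd integer. On $\R^3$, take $\chi\in C_c^\infty$ equal to one on $B_{l+1}$. On $\T^3$, take $\chi=1$. The field
\begin{align*}
&X_\lambda=\operatorname{curl}\big(0,-\lambda^{-1}\chi\cos\lambda x_1,0\big)
\end{align*}
is divergence free and equals $(0,0,\sin\lambda x_1)$ on $B_{l+1}$. It satisfies $\|X_\lambda\|_{H_h^a}\leq c\lambda^a$ for $a=-1$ and $a=2$, hence for all $a\in[-1,2]$. For $\eta>0$, set
\begin{align*}
&Y=\eta\lambda^{s-2}\sin(\lambda^2t)X_\lambda,\qquad f^*=\partial_tY-\Delta_hY.
\end{align*}
The norm of $f^*$ in $L^2(0,T;H_h^{-s})$ is at most $c\eta$, uniformly in $\lambda$. The function \eqref{zeta} associated with $f+f^*$ is $\zeta+Y_3$. Take $\tau=\pi\lambda^{-2}$. Since $\lambda|y_k|$ is an odd multiple of $\pi$,
\begin{align*}
&\delta^\tau\delta_{y_k}Y_3=4\eta\lambda^{s-2}\sin(\lambda^2t)\sin(\lambda x_1),\qquad x\in B_l.
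\end{align*}
By \eqref{smoothpart}, $|\delta^\tau\delta_{y_k}\zeta|\leq\tau|\ln\tau|^3$ outside a set of measure $c|\ln\tau|^{-6}$. So for the force $f+f^*$,
\begin{align*}
m_{B_l}(y_k,\tau)&\leq\Big|\Big\{(t,x)\in(0,T)\times B_l;\ |\sin(\lambda^2t)\sin(\lambda x_1)|\leq\frac{c(\ln\lambda)^3}{\eta\lambda^s}\Big\}\Big|+\frac c{(\ln\lambda)^6}.
\end{align*}
This tends to zero when $\lambda\to\infty$. Hence $f+f^*\in\mathcal U_{kl}$ for large $\lambda$, and $\eta$ is arbitrary.\cqfd

\begin{lemma}\label{random}
Let $f\in L^2(0,T;H_h^{-1})$, and let $Z$ satisfy \eqref{noise}-\eqref{nondeg}. Then $(f,Z)$ is almost surely rough.
\end{lemma}

\noindent\underline{Proof of Lemma \ref{random}.}\\
Set $\kappa_y(x)=\sum_k|\delta_y\sigma_{k,3}(x)|^2$. At a point $x$ where \eqref{nondeg} holds, at most two unit vectors $e\in\R^2$ are orthogonal to all the $\nabla_h\sigma_{k,3}(x)$. By Fubini's theorem, there is a unit vector $e$ such that $\sum_k|e\cdot\nabla_h\sigma_{k,3}|^2>0$ a.e. The $\sigma_k$ are of class $C^1$. So for a.a. $x$, $\kappa_{re}(x)>0$ for all small $r\neq0$, and
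\begin{align}\label{kappa}
&\lim_{r\to0}\big|B_l\cap\{\kappa_{re}=0\}\big|=0.
\end{align}
For given $(t,x)$, the random variable $\delta^\tau\delta_y\zeta(t,x)$ is Gaussian, with variance $\tau\kappa_y(x)$. Whatever its mean, if $\kappa_y(x)>0$,
\begin{align*}
&\mathbb P\big(|\delta^\tau\delta_y\zeta(t,x)|\leq\tau|\ln\tau|^3\big)\leq\kappa_y(x)^{-1/2}\,\tau^{1/2}|\ln\tau|^3.
\end{align*}
By dominated convergence, $\limsup_{\tau\to0}\mathbb E\,m_{B_l}(y,\tau)\leq T|B_l\cap\{\kappa_y=0\}|$. Using Fatou's lemma twice and \eqref{kappa},
\begin{align*}
&\mathbb E\Big(\liminf_{i\to\infty}\ \liminf_{j\to\infty}\ m_{B_l}(e/i,1/j)\Big)=0.
\end{align*}
This holds for every integer $l$, so \eqref{rough} holds almost surely.\cqfd

\noindent\underline{Proof of Theorem \ref{main}.}\\
Roughness does not involve $u_0$. So all statements except the existence of a martingale solution follow from Lemmas \ref{roughlemma}, \ref{generic} and \ref{random}, with $Z^n=Z$.

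For the martingale solution, let the $J_n$ be convolutions. Write $\Psi_n(Z)$ for the unique solution of \eqref{app} driven by the path $Z$. When $Z$ ranges over a compact subset of $\Zc$, the bounds in the proof of Lemma \ref{bounds} are uniform in $Z$ and $n$. The $\Psi_n(Z)$ then stay in a compact subset of the Polish space $\mathcal X=C([0,T];H^{-1}_{loc})$. The law of $Z$ is tight, so the laws of $(\Psi_n(Z),Z)$ are tight on $\mathcal X\times\Zc$.

By Skorokhod's theorem, along a subsequence there are copies $(u^n,Z^n)$ of these pairs converging almost surely to some $(u,\bar Z)$. Almost surely $u^n=\Psi_n(Z^n)$. The process $\bar Z$ has the law of $Z$, so $(f,\bar Z)$ is almost surely rough. By Lemma \ref{roughlemma}, applied path by path, $u$ is almost surely a Leray solution driven by $\bar Z$.

For each $t$, the increments of $Z^n$ after time $t$ are independent of $(u^n,Z^n)|_{[0,t]}$. Independence is preserved by convergence in law. Hence $\bar Z$ is a Wiener process for the filtration generated by $(u,\bar Z)$, to which $u$ is adapted.\cqfd

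\begin{remark}
If the force is given for all $t\geq0$ and is rough for every integer $T$, a diagonal process gives a Leray solution on $[0,\infty)$. This is almost surely the case in Theorem \ref{main} (ii).
\end{remark}

\begin{remark}
The proof of Lemma \ref{strong} uses the initial data only through their $L^2$ bound. In that generality, nothing more can be obtained on the set $\{\nabla_hw=0\}$. On $\T^3$, with $f=Z=0$ and $\eps_n=n^{-2}$, the shear flows $u^n=e^{-8\pi^2t}\sin(2\pi x_2)\sin(2\pi nx_3)\,e_1$ are exact solutions with $w^n=0$ and no strongly convergent subsequence. To settle the unforced problem by this method, one would have to show that a fixed $u_0$ creates no such oscillations on $\{\nabla_hw=0\}$.
\end{remark}

\end{document}
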